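\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Beyond the $n/\log n$ variance bound]{Beyond the $n/\log n$ Variance Bound in First and Last Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_n$ be the passage time from $(0,0)$ to $(n,n)$ in last passage percolation on $\Z^2$, or from $0$ to $ne_1$ in first passage percolation on $\Z^d$, $d\ge2$, with general i.i.d.\ weights having an exponential moment. We prove that $\Var(T_n)\le n^{1-c/\log\log n}$ for large $n$, where $c>0$ is an absolute constant. This improves the bound $n/\log n$ of Benjamini, Kalai and Schramm by more than any power of $\log n$. We obtain the corresponding bounds for the rate of convergence to the time constant and for the almost sure fluctuations of the sequence $\{T_n\}$. The proof uses neither hypercontractivity nor any curvature assumption. Its main step shows that the Efron--Stein inequality over slabs cannot be close to an equality, because near equality would force a geodesic to coalesce with the geodesic of a translated problem.
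\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

First and last passage percolation assign i.i.d.\ weights to a lattice and optimize the total weight of a path between two points. In the plane, both models are expected to belong to the Kardar--Parisi--Zhang class for essentially every light-tailed weight distribution. This is well understood for a few distributions with an algebraic structure, and poorly understood otherwise. We work with general weights in the following two models.

\begin{definition}\label{d:models}
Let $\xi$ be a non-constant random variable with $\E e^{\alpha|\xi|}<\infty$ for some $\alpha>0$.
\begin{itemize}
\item In \emph{last passage percolation} (LPP), the vertices of $\Z^2$ carry independent copies of $\xi$. The weight of an up/right path is the sum of the weights of its vertices, the first vertex excluded. We let $T_n$ be the largest weight of such a path from $0$ to $x_n=(n,n)$.
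\item In \emph{first passage percolation} (FPP), the edges of $\Z^d$, $d\ge2$, carry independent copies of $\xi$. Here we assume that $\xi\ge0$ and that $\P(\xi=0)$ is smaller than the bond percolation threshold of $\Z^d$. We let $\tau(y,z)$ be the infimum of the weights of nearest neighbour paths from $y$ to $z$, and $T_n=\tau(0,x_n)$ with $x_n=ne_1$.
\end{itemize}
In both models $\mu=\lim_n \E T_n/n$ exists and is finite \cite{K86,Martin}.
\end{definition}

For LPP with exponential weights, $\mu=4$ and $T_n$ fluctuates on the scale $n^{1/3}$ \cite{Jo}. Even the almost sure behaviour is known. Ledoux \cite{Ledoux} showed that the upward excursions of $T_n-4n$ have order $n^{1/3}(\log\log n)^{2/3}$. Basu, Ganguly, Hegde and Krishnapur \cite{BGHK} showed that the downward excursions have order $n^{1/3}(\log\log n)^{1/3}$. The constants were found in \cite{BBBK}. These results use identities in law with the largest eigenvalues of Laguerre ensembles.

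For general weights there are no such identities, and the upper bounds on fluctuations have stayed within logarithmic factors of those for a random walk. Kesten \cite{K93} proved $\Var(T_n)=O(n)$ in FPP, and Benjamini, Kalai and Schramm \cite{BKS} improved this to $O(n/\log n)$. To our knowledge, that order has not been improved for general lattice weights. Our first main result does so. Throughout, $|\cdot|$ is the $\ell^1$ norm.

\begin{maintheorem}\label{t:var}
There is an absolute constant $c>0$ such that, with $Q(n)=n^{\frac12-\frac{c}{\log\log n}}$, both models satisfy
\[
\Var(T_n)\le Q(n)^2\qquad\text{and}\qquad \P\big(|T_n-\E T_n|\ge Q(n)\big)\le e^{-\log^2 n}
\]
for all large $n$. In FPP the same bounds hold for $\tau(0,x)$, uniformly over $x\in\Z^d$ with $|x|=n$.
\end{maintheorem}

The meaning of ``large'' depends on the law of $\xi$ and on $d$. The second main result concerns the quantity studied in \cite{Ledoux,BGHK}, the deviation from the linear term along the whole sequence.

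\begin{maintheorem}\label{t:as}
In both models, $|\E T_n-\mu n|\le Q(n)$ for all large $n$. Almost surely, $|T_n-\mu n|\le 2Q(n)$ for all large $n$. In particular, for every $A>0$,
\[
\frac{(\log n)^A}{\sqrt n}\,(T_n-\mu n)\longrightarrow0\qquad\text{almost surely.}
\]
\end{maintheorem}

These theorems fall short of a bound $n^{1-c}$ on the variance. Section \ref{s:sharp} explains where the factor $\log\log n$ is lost.

To treat the two models together, \emph{from now on we reverse the sign of all weights in FPP}, and hence the signs of $T_n$ and $\mu$. A \emph{site} is a vertex in LPP and an edge in FPP. We write $\omega$ for the configuration of site weights and $T(y,z)$ for the supremum of the weights of paths from $y$ to $z$. In LPP this notation presupposes that $z-y$ has non-negative coordinates. A \emph{geodesic} is a self-avoiding path attaining the supremum. In FPP the weights are now non-positive, so erasing loops cannot lower the weight of a path. Thus, in both models, paths can be concatenated freely, $T$ is superadditive, and subpaths of geodesics are geodesics.

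Call a linear form $\ell$ \emph{dominating} if $\E T(0,v)\le\ell(v)$ for all $v$. By reflection symmetry and superadditivity, the form
\[
\ell_0(v)=\tfrac{\mu}{2}(v_1+v_2)\quad\text{(LPP)},\qquad \ell_0(v)=\mu v_1\quad\text{(FPP)}
\]
is dominating. Both theorems will be deduced from the following estimate.

\begin{proposition}\label{p:main}
There is an absolute constant $c_1>0$ such that the following holds for all large $N$. Let $\ell=\ell_0$ in LPP, and let $\ell$ be any dominating form in FPP. If $|x|=N$ and $\E T(0,x)\ge \ell(x)-N^{0.6}$, then
\[
\P\Big(|T(0,x)-\E T(0,x)|\ge N^{\frac12-\frac{c_1}{\log\log N}}\Big)\le e^{-\log^2N}.
\]
\end{proposition}

\subsection{Background and related results}
The bound of \cite{BKS} was proved for two-valued weights, by combining hypercontractivity with an average over translates of the endpoints. It was extended to wide classes of weights in \cite{BR,DHS}, and to directed models in \cite{Graham,AZ}; see also the books \cite{ADH,Chatterjee}. The method gains one logarithm and does not iterate. For the convergence of $\E T_n/n$ in FPP, the bound $|\E T_n-\mu n|=O(\sqrt n\log n)$ is due to Alexander \cite{A93,A97}, and $O(\sqrt{n\log n})$ to Tessera \cite{Tessera}. For directed polymers, \cite{AZ} gives $O(\sqrt{n/\log n}\,\log\log n)$.

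Stronger conclusions are available under additional structure. Tracy--Widom fluctuations hold for general weights in sufficiently thin rectangles \cite{BM}. Optimal tail exponents for general LPP are derived in \cite{GH} from unproved hypotheses on curvature and fluctuations. The closest work to ours is that of Basu, Sidoravicius and Sly \cite{BSS1,BSS2}. They obtain a polynomial improvement of the variance for a class of rotationally invariant models in the plane, where the limit shape is a disc, through a multi-scale argument that gains a constant factor from one scale to the next. We share that overall plan, but the source of the gain is different and requires no knowledge of the limit shape. Recent progress on the limit shape and on bigeodesics in planar FPP \cite{OA1,OA2} is not used here.

Several of our tools are borrowed. Comparing a passage time with its translates goes back to \cite{BKS}, and translates of geodesics are central to the coalescence theorem of Dembin, Elboim and Peled \cite{DEP}. The van den Berg--Kesten inequality \cite{BK} is a standard way to show that disjoint geodesics are rare; see for example \cite{BHS}. The doubling argument of Section \ref{s:thms} follows \cite{A93,Rhee}. What is new is the use of these tools to exclude near equality in the Efron--Stein inequality.

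\subsection{Organization of the article}
Section \ref{s:thms} records the standard estimates we need, deduces Theorems \ref{t:var} and \ref{t:as} from Proposition \ref{p:main}, and discusses the limits of the method. Section \ref{s:main} proves Proposition \ref{p:main}. Constants $C,C_0,c',\dots$ may depend on the law of $\xi$ and on $d$ unless they are called absolute.

\section{Variance and almost sure bounds: Proofs of Theorems \ref{t:var} and \ref{t:as}}\label{s:thms}

We use four known facts about FPP, written with our sign convention. All four are presented in \cite{ADH}.
\begin{itemize}
\item[(F1)] There is a norm $\nu$ with $\E T(0,kv)/k\to-\nu(v)$ and $\E T(0,v)\le-\nu(v)$ \cite{K86}.
\item[(F2)] There is $a>0$ such that the probability that some self-avoiding path from $0$ has at least $k$ edges and weight above $-ak$ is at most $Ce^{-c'k}$ \cite{K86}.
\item[(F3)] $\P(|T(0,v)-\E T(0,v)|\ge\lambda|v|^{1/2})\le Ce^{-c'\lambda^2}$ for $0\le\lambda\le c'|v|^{1/2}$ \cite{Talagrand}.
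\item[(F4)] $\E T(0,v)\ge-\nu(v)-C|v|^{1/2}\log|v|$ for $|v|\ge2$ \cite{A97}.
\end{itemize}
In both models $|\E T(0,v)|\le C|v|$ and $\E T(0,v)^4\le C|v|^8$. By the latter bound, events of superpolynomially small probability are negligible when computing means and variances.

\begin{lemma}\label{l:good}
There is $C_0$ with the following property. Let $|x|=N$ be large and put $\Lambda=\log^{20}N$. Let $\G$ be the event that
\begin{itemize}
\item[(i)] $|T(y,z)-\E T(y,z)|\le|z-y|^{1/2}\Lambda$ for all $y,z\in[-2C_0N,2C_0N]^d$, and
\item[(ii)] a geodesic from $0$ to $x$ exists, and every such geodesic has at most $C_0N$ steps.
\end{itemize}
Then $\P(\G^c)\le e^{-\log^7N}$.
\end{lemma}

\begin{proof}
With probability at least $1-e^{-c'\log^8N}$, all weights in the box are at most $\log^8N$ in absolute value. In LPP, truncate the weights at this level and apply Azuma's inequality, revealing one antidiagonal at a time. This gives (i), and (ii) is trivial. In FPP, the bound on the weights gives (i) for $|z-y|\le\log^{10}N$, and (F3) with $\lambda=\log^4N$ gives it for the other pairs. Finally, (i) implies $T(0,x)\ge-CN$, so (ii) follows from (F2) when $C_0$ is large.
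\end{proof}

Let $a_n=\mu n-\E T_n$. This sequence is non-negative and subadditive, and $a_n/n\to0$. Let $H_n$ be the set of vertices $v$ with $v_1+v_2=2n$ in LPP, and with $v_1=n$ in FPP. For $v\in H_n$, the vertex $x_{2n}-v$ is a mirror image of $v$, so
\begin{equation}\label{e:reflect}
\E T(0,v)\le\tfrac12\E T_{2n}\qquad(v\in H_n).
\end{equation}

\begin{lemma}\label{l:doubling}
Let $q(n)\ge1$ satisfy $q(2n)\le\frac32q(n)$ for large $n$. Suppose that for every $C$ and all large $n$,
\[
\P\big(T(0,v)>\tfrac12\E T_{2n}+q(n)\big)\le e^{-\frac12\log^2n}\qquad\text{for all }v\in H_n\text{ with }|v|\le Cn .
\]
Then $a_{2n}\le12q(n)$ for large $n$.
\end{lemma}

\begin{proof}
Cut a geodesic from $0$ to $x_{4n}$ at its first visits to $H_n$, $H_{2n}$ and $H_{3n}$. The displacement of each of the four pieces lies in $H_n$. By Lemma \ref{l:good}(ii) and a union bound over polynomially many pairs of endpoints, $\E T_{4n}\le2\E T_{2n}+5q(n)$. Hence $a_{2n}\le\frac12a_{4n}+3q(n)$. Iterate this inequality and use $a_n/n\to0$.
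\end{proof}

By \eqref{e:reflect} and Lemma \ref{l:good}(i), the hypothesis holds with $q(n)=n^{0.54}$. Since $a_{n+1}\le a_n+a_1$, we get
\begin{equation}\label{e:crude}
a_n\le n^{0.55}\qquad\text{for large }n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:var}]
Take $c=c_1/2$. By \eqref{e:crude}, Proposition \ref{p:main} applies to $x=x_n$ and $\ell=\ell_0$. For a general $x$ in FPP, choose a linear form $\ell\ge-\nu$ with $\ell(x)=-\nu(x)$. It is dominating by (F1), and the proposition applies by (F4). This proves the tail bounds, with a threshold that is $o(Q(n))$. The variance bounds follow from the fourth moment bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:as}]
We check the hypothesis of Lemma \ref{l:doubling} with $q(n)=n^{1/2-0.9c_1/\log\log n}$. Let $v\in H_n$ and $|v|\le Cn$, so that $\ell_0(v)=\mu n$ and $|v|\ge n$. If $\E T(0,v)\ge\mu n-|v|^{0.6}$, use Proposition \ref{p:main} and \eqref{e:reflect}. Otherwise \eqref{e:crude} gives $\E T(0,v)\le\frac12\E T_{2n}-\frac12n^{0.6}$, and Lemma \ref{l:good}(i) suffices. Therefore $a_{2n}\le12q(n)$, and so $a_n\le Q(n)$ for all large $n$. The almost sure statement follows from Theorem \ref{t:var} and the Borel--Cantelli lemma.
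\end{proof}

\subsection{Sharpness and possible extensions}\label{s:sharp}
The planar variance is expected to be of order $n^{2/3}$, so Theorem \ref{t:var} should be far from sharp. Our induction gains a fixed factor in the variance each time the length scale is multiplied by a power of $\log N$. A constant ratio of scales would give a polynomial bound. The logarithm is forced by Lemma \ref{l:five}, where we need five blocks whose correlation lengths are comparable. We know only that these lengths lie between $1$ and $N^2$, so we find the blocks by pigeonholing over $O(\log N)$ dyadic classes. We have not been able to exclude that the correlation length grows exponentially from block to block.

Some restriction on the direction is necessary in LPP, since the variance along an axis is linear. In the proof it enters through the last assertion of Lemma \ref{l:time}. The argument uses geodesics in an essential way, and we make no claim about polymers at positive temperature.

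\section{A gain at every scale: Proof of Proposition \ref{p:main}}\label{s:main}

Fix $x$ and $\ell$ as in the proposition, let $\G$ and $\Lambda$ be as in Lemma \ref{l:good}, and write $T(\omega)$ for $T(0,x)$ in the configuration $\omega$. All estimates are for large $N$, uniformly in $x$ and $\ell$.

Here is an outline. We cut space into slabs transversal to $x$, and bound the variance created by one slab, uniformly over almost all configurations outside it. By the Efron--Stein inequality, a union of $L$ slabs creates at most $L$ times as much variance. We will improve $L$ to $(1-\eps)L$.

If this failed, $T$ would be close to a sum of independent contributions of the slabs, and sums over long blocks of slabs would be nearly Gaussian. Now translate the endpoints and the outside configuration sideways. For a suitable translation, the block sums of the two problems are strongly, but not perfectly, correlated. Two such Gaussians are simultaneously large much more often than independent ones. By the van den Berg--Kesten inequality, this can only happen if the two geodesics meet in the block. But geodesics that meet before and after a middle block can be exchanged across it, so the middle block contributes the same amount to both problems. This contradicts the imperfect correlation.

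\subsection{Slabs and the geometry of geodesics}
Put $D=N^{0.61}$.

\begin{lemma}\label{l:time}
There are a linear form $t$ with bounded integer coefficients and a non-zero vector $\ee\in\Z^d$ of bounded norm, with $t(\ee)=0$, such that the following holds on $\G$. If $y$ precedes $z$ on a geodesic from $0$ to $x$, then
\begin{equation}\label{e:forward}
|z-y|\le t(z)-t(y)+D.
\end{equation}
In LPP, moreover, no such geodesic makes $D$ consecutive steps in the same direction.
\end{lemma}

\begin{proof}
We have $T(0,x)=T(0,y)+T(y,z)+T(z,x)$. Replace the four terms by their means using Lemma \ref{l:good}(i). Since $\ell$ is dominating and $\E T(0,x)\ge\ell(x)-N^{0.6}$, the vector $v=z-y$ satisfies
\begin{equation}\label{e:deficit}
\E T(0,v)\ge\ell(v)-2N^{0.6}.
\end{equation}

In LPP take $t(v)=v_1+v_2$ and $\ee=(1,-1)$. Then \eqref{e:forward} is trivial. As $\xi$ is not constant, $\mu\ge\E T_1>2\E\xi$. For a straight segment of length $k$, \eqref{e:deficit} gives $k(\mu/2-\E\xi)\le2N^{0.6}$, so $k<D$.

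In FPP choose $c_0>0$ with $\nu\ge c_0|\cdot|$. By (F1) we have $|\ell|\le\nu$, and \eqref{e:deficit} gives $-\ell(v)\ge c_0|v|-2N^{0.6}$. Obtain $t$ by rounding the coefficients of $-2\ell/c_0$ to the nearest integers. Then $t(v)\ge\frac32|v|-4N^{0.6}/c_0$, which implies \eqref{e:forward}. A suitable $\ee$ exists because $d\ge2$.
\end{proof}

We call $t(y)$ the \emph{time} of $y$. The time of an edge is that of its midpoint. Note that $N/2\le t(x)\le CN$. By \eqref{e:forward}, on $\G$ the time never drops by more than $D$ along a geodesic. For an interval $I\subset\R$, the \emph{slab} $I$ is the set of sites with time in $I$. Given a slab, define for $s\in\Z$ the configuration $\theta_s\omega$ by
\[
(\theta_s\omega)_v=\omega_{v-s\ee}\quad\text{for $v$ in the slab},\qquad(\theta_s\omega)_v=\omega_v\quad\text{otherwise}.
\]
This map preserves the conditional law given the weights outside the slab.

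\begin{lemma}\label{l:local}
\emph{(a)} If $\omega,\omega'\in\G$ agree outside the slab $I$, and $\lambda$ is the length of $I\cap[0,t(x)]$, then $|T(\omega)-T(\omega')|\le C(\lambda+D)^{1/2}\Lambda$.

\emph{(b)} Let $I=[a,b)\subset[3D,t(x)-3D]$ with $b-a\ge10D$. If $\omega,\theta_1\omega\in\G$, then $|T(\omega)-T(\theta_1\omega)|\le N^{0.31}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a geodesic for $\omega$. In each part we prove one of the two inequalities. The other is symmetric.

(a) If $\gamma$ avoids the slab, then $T(\omega')\ge T(\omega)$. Otherwise let $y$ be the start of its first step in the slab and $z$ the end of its last one. By \eqref{e:forward}, $|z-y|\le\lambda+CD$. Replace the part of $\gamma$ between $y$ and $z$ by a best path for $\omega'$. By Lemma \ref{l:good}(i), applied in both configurations, the loss is at most $2|z-y|^{1/2}\Lambda$.

(b) Pick vertices $y_1,z_1,y_2,z_2$ of $\gamma$ whose times are within $O(1)$ of $a-2D$, $a+2D$, $b-2D$, $b+2D$, respectively. By \eqref{e:forward}, they are visited in this order and $|z_i-y_i|\le6D$. Also $\gamma$ avoids the slab before $y_1$ and after $z_2$, and stays inside it between $z_1$ and $y_2$. In the configuration $\theta_1\omega$, follow $\gamma$ to $y_1$, a best path to $z_1+\ee$, the translate $\gamma+\ee$ to $y_2+\ee$, a best path to $z_2$, and then $\gamma$. By Lemma \ref{l:good}(i), the loss is at most $CD^{1/2}\Lambda\le N^{0.31}$, provided that
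\[
\E T(0,v\pm\ee)\ge\E T(0,v)-C|v|^{1/2}\qquad\text{for }v=z_i-y_i.
\]
In FPP this follows from superadditivity. In LPP both coordinates of $v$ are positive, by Lemma \ref{l:time}. Take a geodesic from $0$ to $v$ and change its last vertical step into a horizontal one. The new path ends at $v+\ee$. It trades a horizontal segment ending at $v$ for one of the same length ending at $v+\ee$. By Doob's inequality for the partial sums along these two rows, the mean loss is at most $C|v|^{1/2}$. The case $v-\ee$ is the same with the axes exchanged.
\end{proof}

\subsection{The induction on scales}
Let $Y$ be the largest weight of a self-avoiding path from $0$ to $x$ within $[-C_0N,C_0N]^d$, up/right in LPP, with the value clipped to $[-N^2,N^2]$. This is a bounded function of finitely many weights, and $Y=T$ on $\G$.

We first fix the absolute constants. Let $\bar\Phi$ be the upper tail function of the standard Gaussian law. Choose $K>1$ so large that
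\begin{equation}\label{e:K}
h:=\tfrac14\bar\Phi\big(1.01(K+1)\big)\ge400\,\bar\Phi(K-1)^2,\qquad\text{and put}\quad\eps=10^{-12}h^8.
\end{equation}
The parameters that depend on $N$ are
\[
m=\lceil\log^5N\rceil,\quad L=m^2,\quad r=N^{0.7},\quad\eta=e^{-\log^4N},\quad u_k=\big((1-\eps)L\big)^k\,r\Lambda^3.
\]
Let $k_*$ be the largest integer with $n_*:=rL^{k_*}\le N^{0.8}$. Then
\begin{equation}\label{e:kstar}
\frac{\log N}{101\log\log N}\le k_*\le\frac{\log N}{\log\log N}.
\end{equation}
For $0\le k\le k_*$, a \emph{slab of level $k$} is a slab $[jrL^k,(j+1)rL^k)\subset[n_*,t(x)-n_*]$ with $j\in\Z$. Each slab of level $k+1$ is the union of $L$ slabs of level $k$, which we call its \emph{cells}.

Write $\P_I,\E_I,\Var_I$ for conditioning on the weights outside the slab $I$. If $I$ has level $k$, call the configuration outside it \emph{tame} when $\P_I(\G^c)\le\eta^{k+1}$. We will prove the following statement by induction on $k$, with an absolute constant $\Gamma$.

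\medskip
\noindent$(\mathrm S_k)$\quad\emph{For every slab $I$ of level $k$, every tame configuration outside it, and $4\le p\le\log^2N$,}
\[
\Var_IY\le u_k\qquad\text{and}\qquad\|Y-\E_IY\|_{L^p(\P_I)}\le\Gamma\sqrt{pu_k}.
\]

Suppose that $(\mathrm S_k)$ holds. Let $W$ be a slab of level $k+1$ with a tame configuration outside it, and let $I$ be one of its cells. By Markov's inequality, the configuration outside $I$ is tame except with $\P_W$-probability $\eta$. Since $|Y|\le N^2$, for $4\le p\le\log^2N$ we get
\begin{equation}\label{e:cells}
\|\Var_IY\|_{p/2}\le u_k+1,\qquad\|Y-\E_IY\|_p\le\Gamma\sqrt{pu_k}+1,
\end{equation}
with norms taken under $\P_W$. The core of the proof is the next statement, proved in Section \ref{s:gain}.

\begin{proposition}\label{p:gain}
Assume $(\mathrm S_k)$ for some $k<k_*$. Then $\Var_WY\le(1-\eps)Lu_k$ for every slab $W$ of level $k+1$ and every tame configuration outside it.
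\end{proposition}

For the higher moments we use Pinelis's form of the Burkholder--Rosenthal inequality \cite[Theorem 4.1]{Pinelis}. For martingale differences $d_j$ adapted to $(\mathcal F_j)$ and $p\ge2$, it states that
\[
\Big\|\sum_jd_j\Big\|_p\le C_1\sqrt p\,\Big\|\sum_j\E[d_j^2\mid\mathcal F_{j-1}]\Big\|_{p/2}^{1/2}+C_1p\,\big\|\max_j|d_j|\big\|_p,
\]
where $C_1\ge1$ is absolute. If the random weights are split into slabs $I_1,\dots,I_M$ and revealed in this order, then $d_j=\E[Y-\E_{I_j}Y\mid\mathcal F_j]$. By Jensen's inequality,
\begin{equation}\label{e:rosenthal}
\|Y-\E Y\|_p\le C_1\sqrt p\,\Big(\sum_j\|\Var_{I_j}Y\|_{p/2}\Big)^{1/2}+C_1pM^{1/p}\max_j\|Y-\E_{I_j}Y\|_p.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:main}, given Proposition \ref{p:gain}]
Take $\Gamma=4C_1$. For a slab $I$ of level $0$ with a tame configuration outside it, let $Y'$ be obtained by resampling $I$. By Lemma \ref{l:local}(a),
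\[
\|Y-\E_IY\|_p\le\|Y-Y'\|_p\le C\sqrt r\,\Lambda+2N^2(2\eta)^{1/p}\le\sqrt{u_0},
\]
which proves $(\mathrm S_0)$.

Assume $(\mathrm S_k)$. Proposition \ref{p:gain} gives the variance bound in $(\mathrm S_{k+1})$. For the moment bound, apply \eqref{e:rosenthal} under $\P_W$ to the $L$ cells, and use \eqref{e:cells}. The first term is at most $2C_1\sqrt{pu_{k+1}}$. The second is $o(\sqrt{pu_{k+1}})$, because $pL^{1/4}=o(L^{1/2})$. This proves $(\mathrm S_{k+1})$, so $(\mathrm S_{k_*})$ holds.

Now apply \eqref{e:rosenthal} under $\P$, with $p=\log^2N$, to the slabs of level $k_*$ and the two remaining half-spaces. There are at most $CN/n_*$ slabs. They satisfy \eqref{e:cells} with $k=k_*$, since $\P(\G^c)\le\eta^{k_*+2}$. For each half-space $I$, Lemma \ref{l:local}(a) and Jensen's inequality give
\[
\|\Var_IY\|_{p/2}^{1/2}\le\|Y-\E_IY\|_p\le C\sqrt{n_*}\,\Lambda .
\]
Recall that $u_{k_*}=(1-\eps)^{k_*}n_*\Lambda^3$, that $n_*\le N^{0.8}$, and that $(1-\eps)^{k_*}=N^{-o(1)}$. Hence
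\[
\|Y-\E Y\|_p\le\Lambda^2\sqrt N\,(1-\eps)^{k_*/2}.
\]
By Markov's inequality, $|Y-\E Y|$ exceeds $e^2$ times this bound with probability at most $e^{-2\log^2N}$. Finally, $Y=T$ on $\G$ and $|\E Y-\E T|\le1$. In view of \eqref{e:kstar}, the proposition holds with $c_1=\eps/300$.
\end{proof}

\subsection{The passage time is not nearly additive}\label{s:gain}
We now prove Proposition \ref{p:gain}. Fix $W$ and a tame configuration outside it, and write $u=u_k$. In this subsection $\P$, $\E$, $\Var$ and all norms refer to $\P_W$, and $\theta_s$ translates the weights in $W$. Assume, for a contradiction, that
\begin{equation}\label{e:contra}
\Var Y>(1-\eps)Lu.
\end{equation}

Number the cells $1,\dots,L$ in order of time. Let $Y-\E Y=\sum_{S\ne\emptyset}Y_S$ be the Hoeffding decomposition with respect to the cells. Thus $Y_S$ depends only on the cells in $S$, and has mean zero when any one of them is averaged out. Put $\phi_j=Y_{\{j\}}$. Since $\phi_j$ is a conditional expectation of $Y-\E_jY$, \eqref{e:cells} gives
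\begin{equation}\label{e:phi}
\|\phi_j\|_2^2\le\E\Var_jY\le(1+\eps)u,\qquad\|\phi_j\|_4\le3\Gamma\sqrt u.
\end{equation}

Group the cells into $m$ consecutive \emph{blocks} of $m$ cells each. For a block $B$ put $\sigma_B^2=\sum_{j\in B}\|\phi_j\|_2^2$. Provided that $\sigma_B>0$, write
\begin{equation}\label{e:AR}
Y-\E_BY=\sigma_B(A_B+R_B),\qquad A_B=\frac1{\sigma_B}\sum_{j\in B}\phi_j.
\end{equation}
The variable $A_B$ has mean zero and variance one, and depends only on the weights in $B$. The remainder $\sigma_BR_B$ is the sum of the $Y_S$ with $|S|\ge2$ and $S\cap B\ne\emptyset$. Call $B$ \emph{additive} if $\sigma_B^2\ge mu/2$ and $\|R_B\|_2^2\le\sqrt\eps$.

For a function $F$ of the weights put $F^s=F\circ\theta_s$. The map $\theta_s$ preserves the measure and acts on each cell separately, so \eqref{e:AR} also holds for $Y^s,A_B^s,R_B^s$. Define
\[
\Delta_B(s)=\|A_B-A_B^s\|_2.
\]

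\begin{lemma}\label{l:five}
There are five additive blocks $B_1,\dots,B_5$, in increasing order of time, and an integer $s$ such that
\[
\Delta_{B_i}(s)\le\tfrac14\quad\text{for all }i,\qquad\Delta_{B_3}(s)\ge\tfrac1{10}.
\]
No two of these blocks are adjacent, and none is the first or last block of $W$.
\end{lemma}

\begin{proof}
We have $\sum_j\E\Var_jY=\sum_S|S|\,\|Y_S\|_2^2$. By \eqref{e:contra} and \eqref{e:phi}, it follows that $\sum_S(|S|-1)\|Y_S\|_2^2\le2\eps Lu$. Hence
\[
\sum_{|S|\ge2}|S|\,\|Y_S\|_2^2\le4\eps Lu,\qquad\sum_B\sigma_B^2\ge(1-3\eps)Lu.
\]
By the first inequality, at most $8\sqrt\eps\,m$ blocks have $\|Y-\E_BY\|_2^2-\sigma_B^2>\frac12\sqrt\eps\,mu$. By the second, and since $\sigma_B^2\le(1+\eps)mu$ for every block, at most $8\eps m$ blocks have $\sigma_B^2<mu/2$. All other blocks are additive. So at least $m/3$ additive blocks have even index and are not the last block.

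Let $B$ be one of them. The function $\Delta_B$ is subadditive. The variable $\sigma_B(A_B-A_B^1)$ is an orthogonal projection of $Y-Y^1$. By Lemma \ref{l:local}(b) and tameness, $\|Y-Y^1\|_2\le N^{0.32}$, whereas $\sigma_B\ge\sqrt r=N^{0.35}$. Thus $\Delta_B(1)\le1/40$. On the other hand, $A_B$ and $A_B^{N^2}$ depend on disjoint sets of weights, so $\Delta_B(N^2)=\sqrt2$. Therefore
\[
s_B=\min\{s\ge1:\Delta_B(s)\ge\tfrac1{10}\}
\]
lies in $[1,N^2]$, and $\Delta_B(s)\le1/8$ for $0\le s\le s_B$. By subadditivity, $\Delta_B(s)\le1/4$ for $0\le s\le2s_B$.

There are only $O(\log N)$ dyadic intervals $[2^i,2^{i+1})$ meeting $[1,N^2]$. Hence five of our $m/3$ blocks have $s_B$ in the same dyadic interval. Take these blocks and $s=s_{B_3}$.
\end{proof}

Fix these blocks and this value of $s$. For $i\ne3$ define
\[
\mathcal H_i=\{A_{B_i}>K,\ A_{B_i}^s>K\},\qquad\mathcal H=\mathcal H_1\cap\mathcal H_2\cap\mathcal H_4\cap\mathcal H_5.
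\]
The four events $\mathcal H_i$ are independent, and do not depend on the weights in $B_3$.

The vector $(A_{B_i},A_{B_i}^s)$ is a sum of $m$ independent centred vectors. By \eqref{e:phi}, their fourth moments are at most an absolute constant times $m^{-2}$. As $m\to\infty$ with $N$, Lyapunov's central limit theorem shows that the vector is asymptotically Gaussian, uniformly in all our choices. Its correlation is $1-\frac12\Delta_{B_i}(s)^2\ge\frac{31}{32}$.

A standard Gaussian pair with such a correlation can be written as $(aU+bV,aU-bV)$. Here $U,V$ are independent standard Gaussians, $1/a\le1.01$ and $b\le1/8$. Both coordinates exceed $K$ when $U>1.01(K+1)$ and $|V|\le1$, and this event has probability at least $2h$. Together with \eqref{e:K}, this gives, for $i\neq3$ and large $N$,
\begin{equation}\label{e:H}
\P(\mathcal H_i)\ge h,\qquad\P(A_{B_i}>K-1)^2\le4\bar\Phi(K-1)^2\le\tfrac1{100}\P(\mathcal H_i).
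\end{equation}

Let $\omega'$ be obtained from $\omega$ by resampling the weights in $B_3$. Let $\G^*$ be the event that all of $\omega,\omega',\theta_s\omega,\theta_s\omega'$ lie in $\G$. By tameness, $\P(\G^*)\ge1-4\eta$. On $\G^*$ choose, by some fixed rule, geodesics $\gamma$ for $\omega$ and $\gamma'$ for $\omega'$. Let $\gamma^s$ be the translate by $-s\ee$ of a geodesic for $\theta_s\omega$. Inside $W$, the weights collected by this last geodesic are the $\omega$-weights of the sites of $\gamma^s$.

We next show that these paths are likely to meet on $\mathcal H$. We use the van den Berg--Kesten inequality \cite{BK,A93} in the following form. Consider finitely many independent real variables $\omega_v$. For $j=1,2$, let $\mathcal A_j$ be the event that $\sum_{v\in S}\omega_v\ge a$ for at least one pair $(S,a)$ in a given finite family $\mathcal S_j$. Then
\begin{equation}\label{e:BK}
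\P\big(\mathcal A_1\text{ and }\mathcal A_2\text{ hold with disjoint sets }S\big)\le\P(\mathcal A_1)\P(\mathcal A_2).
\end{equation}
To verify this for arbitrary laws, let the second family use an independent copy $\tilde\omega_v$ in place of $\omega_v$, one index at a time, keeping the requirement of disjointness. Given the other variables, each replacement turns an event $\{\omega_v\ge a_1\}\cup\{\omega_v\ge a_2\}$ into $\{\omega_v\ge a_1\}\cup\{\tilde\omega_v\ge a_2\}$, with $a_1,a_2\in[-\infty,\infty]$. The probability does not decrease, and \eqref{e:BK} follows.

\begin{lemma}\label{l:meet}
Let $\mathcal M$ be the event that $\G^*$ holds, that $\gamma$ and $\gamma^s$ share a site in each of $B_1$ and $B_5$, and that $\gamma$ and $\gamma'$ share a site in each of $B_2$ and $B_4$. Then
\[
\P(\mathcal H\cap\mathcal M)\ge0.96\,\P(\mathcal H)-64\sqrt\eps-4\eta.
\]
\end{lemma}

\begin{proof}
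Fix $i\ne3$ and put $B=B_i$. Let $(Y_1,Y_2)$ be $(Y(\omega),Y^s(\omega))$ if $i\in\{1,5\}$, and $(Y(\omega),Y(\omega'))$ if $i\in\{2,4\}$. Let $\mathcal D$ be the event that $\G^*$ holds and the two corresponding paths share no site in $B$. Here $\P_B$ denotes conditioning on all weights outside $B$, including the resampled ones.

By \eqref{e:AR}, for $j=1,2$ we have $Y_j-\E_BY_j=\sigma_B(A_j+R_j)$. Here $A_j$ is $A_B$ or $A_B^s$, and $R_j$ has the law of $R_B$. Put
\[
\mathcal A_j=\big\{Y_j\ge\E_BY_j+(K-\tfrac12)\sigma_B\big\},\qquad r_j=\P_B\big(|R_j|\ge\tfrac12\big).
\]
Since $B$ is additive, $\E r_j\le4\sqrt\eps$. Given the weights outside $B$, the event $\mathcal A_j$ has the form required in \eqref{e:BK}, the sets $S$ being the intersections of paths with $B$. On $\mathcal D\cap\mathcal A_1\cap\mathcal A_2$ the two geodesics provide disjoint sets. Also $\P_B(\mathcal A_j)\le\P(A_B>K-1)+r_j$. By \eqref{e:BK} and \eqref{e:H},
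\[
\P_B(\mathcal D\cap\mathcal A_1\cap\mathcal A_2)\le\P(A_B>K-1)^2+r_1+r_2\le\tfrac1{100}\P(\mathcal H_i)+r_1+r_2.
\]
On $\mathcal H_i$, the event $\mathcal A_j$ holds unless $|R_j|\ge\frac12$. Hence
\[
\P_B(\mathcal D\cap\mathcal H_i)\le\tfrac1{100}\P(\mathcal H_i)+2r_1+2r_2.
\]
The other three events that define $\mathcal H$ are determined by the weights outside $B$. Multiplying by their indicator and taking expectations gives $\P(\mathcal D\cap\mathcal H)\le\frac1{100}\P(\mathcal H)+16\sqrt\eps$. Sum over the four values of $i$.
\end{proof}

The next lemma is deterministic. It says that on $\mathcal M$ the translated problem can copy the response of the original problem to the resampling of $B_3$.

\begin{lemma}\label{l:exchange}
On $\mathcal M$ we have $Y^s(\omega')-Y^s(\omega)\ge Y(\omega')-Y(\omega)$.
\end{lemma}

\begin{proof}
On $\G^*$ the four values of $Y$ are the unrestricted passage times. The shared sites give vertices $y_1,y_5$ on both $\gamma$ and $\gamma^s$, and $y_2,y_4$ on both $\gamma$ and $\gamma'$. The time of $y_i$ is within $O(1)$ of $B_i$. Write $\gamma[y,z]$ for the subpath from $y$ to $z$, and $w,w'$ for weights in $\omega,\omega'$.

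Every block has thickness at least $r\gg D$. So \eqref{e:forward} and the spacing in Lemma \ref{l:five} have three consequences. Each path visits those $y_i$ that we marked on it in increasing order. Its subpaths between these vertices stay inside $W$. Its parts before $y_1$ or $y_2$, and after $y_4$ or $y_5$, avoid $B_3$.

The paths $\gamma'[0,y_2]$ and $\gamma'[y_4,x]$ have the same weights in $\omega$ and $\omega'$. Since $\gamma$ is optimal for $\omega$, they weigh no more than $\gamma[0,y_2]$ and $\gamma[y_4,x]$. Therefore
\begin{equation}\label{e:ex1}
Y(\omega')-Y(\omega)\le w'(\gamma'[y_2,y_4])-w(\gamma[y_2,y_4]).
\end{equation}
The optimality of $\gamma$ also gives
\begin{equation}\label{e:ex2}
w(\gamma[y_1,y_5])\ge w(\gamma^s[y_1,y_5]).
\end{equation}
In $\gamma^s$, replace the part between $y_1$ and $y_5$ by the concatenation of $\gamma[y_1,y_2]$, $\gamma'[y_2,y_4]$ and $\gamma[y_4,y_5]$. Translate the result by $s\ee$. This is a path from $0$ to $x$, and its weight in $\theta_s\omega'$ is
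\[
Y^s(\omega)-w(\gamma^s[y_1,y_5])+w(\gamma[y_1,y_5])-w(\gamma[y_2,y_4])+w'(\gamma'[y_2,y_4]).
\]
By \eqref{e:ex1} and \eqref{e:ex2}, this is at least $Y^s(\omega)+Y(\omega')-Y(\omega)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:gain}]
Write $J=B_3$ and
\[
Z=\frac{Y^s(\omega')-Y^s(\omega)-Y(\omega')+Y(\omega)}{\sigma_J}.
\]
Lemmas \ref{l:meet} and \ref{l:exchange} give
\begin{equation}\label{e:lower}
\P(\mathcal H\cap\{Z\ge0\})\ge0.96\,\P(\mathcal H)-64\sqrt\eps-4\eta.
\end{equation}
On the other hand, $\E_JY$ and $\E_JY^s$ take the same values at $\omega$ and $\omega'$. By \eqref{e:AR}, we have $Z=Z_0+Z_1$, where
\[
Z_0=(A_J^s-A_J)(\omega')-(A_J^s-A_J)(\omega),\qquad\|Z_1\|_2\le4\eps^{1/4}.
\]
The variable $Z_0$ depends only on the two copies of the weights in $J$, so it is independent of $\mathcal H$. It is centred and asymptotically Gaussian, with variance $2\Delta_J(s)^2\ge1/50$. Hence $\P(Z_0\ge-1/100)\le0.6$ for large $N$. By Chebyshev's inequality for $Z_1$,
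\begin{equation}\label{e:upper}
\P(\mathcal H\cap\{Z\ge0\})\le0.6\,\P(\mathcal H)+160000\sqrt\eps.
\end{equation}
We have $\P(\mathcal H)\ge h^4$ by \eqref{e:H}, and $\sqrt\eps=10^{-6}h^4$ by \eqref{e:K}. So \eqref{e:lower} and \eqref{e:upper} give $0.36\,h^4\le0.17\,h^4+4\eta$, which is false for large $N$. Thus \eqref{e:contra} cannot hold.
\end{proof}

\end{document}
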